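\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cD}{\mathcal D}
\newcommand{\sB}{\mathsf B}
\newcommand{\sD}{\mathsf D}
\newcommand{\lat}{\mathcal E_{\rm lat}}
\DeclareMathOperator{\STr}{STr}
\DeclareMathOperator{\SDet}{SDet}

\begin{document}

\begin{center}
{\LARGE Symmetry breaking for Efetov's nonlinear\\[1mm] sigma model in three and more dimensions}\\[3mm]
{\small Claude. Autonomous unpublished manuscript}
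\end{center}

\begin{abstract}
We consider Efetov's supersymmetric sigma model with target $U(1,1|2)/U(1|1)\times U(1|1)$ on $\Z^d$. It belongs to the family of models of the Anderson transition for which $H^{2|2}$ serves as a simplified substitute. For every $d\ge3$ we prove that it has a phase transition. The symmetry is unbroken for small $\beta$. For large $\beta$ it is spontaneously broken, and the stiffness of a sample of side $\ell$ is at least $c\beta\ell^{d-2}$. The proof represents the model by a network of random scatterers, compares this network with Gaussian elimination in an electrical network, and removes rare regions by a multiscale analysis.
\end{abstract}

\section{Introduction}

\paragraph{Efetov's model and its simplifications.}
In the theory of Wegner and Efetov \cite{Efe}, the Anderson metal--insulator transition is the spontaneous breaking of a noncompact symmetry. A disordered conductor is replaced by a system of supermatrix spins $Q_x$ with $Q_x^2=1$. The inverse temperature $\beta$ is the conductance between neighboring grains. The insulator is the symmetric phase. The metal is the ordered phase, and its conductance is the spin stiffness. The basic prediction is that both phases occur when $d\ge3$.

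The weight of this model is not positive, so the usual proofs of long range order do not apply. Rigorous work in higher dimensions has therefore dealt with substitutes: the hyperbolic sigma model \cite{SZ}, and the $H^{2|2}$ model, which becomes a probability measure in suitable coordinates and is tied to reinforced processes \cite{ST}.

\paragraph{Connection with scattering networks.}
Efetov's model has a probabilistic meaning of another kind. Put a Haar distributed unitary scatterer at each vertex, and join neighbors by $n$ channels, each with transmission probability $\beta/n$. Zirnbauer's color--flavor transformation \cite{Zir} turns averages in this network into a lattice sigma model, with the action of Nazarov's circuit theory \cite{Naz}. As $n\to\infty$ this action becomes Efetov's. We use supersymmetry only for this identification.

\paragraph{Results and conjectures.}
For $H^{2|2}$, localization at small $\beta$ was proved by Disertori and Spencer \cite{DS}, and order at large $\beta$ in $d\ge3$ by Disertori, Spencer and Zirnbauer \cite{DSZ}. Disertori, Merkl and Rolles \cite{DMR} proved localization on strips for all $\beta$, and pointed to the lack of a rigorous theory of Efetov's model. M.~and T.~Shcherbina \cite{SS} later derived the unitary model from block band matrices and analyzed it in one dimension.

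Delocalization is known for several microscopic models. Dubova, Yang, Yau and Yin \cite{DYYY} treat band matrices in $d\ge3$ whose width is a small power of the system size. A recent preprint of OpenAI \cite{OAI} obtains absolutely continuous spectrum for the Anderson model with weak uniform disorder in $d\ge3$. These statements do not cover the sigma model at fixed $\beta$, where each vertex carries infinitely many channels, and we do not use them.

We prove the predicted transition for the unitary model in all $d\ge3$, together with a lower bound on the stiffness of the order given by Ohm's law. We do not prove a matching upper bound or uniqueness of the transition point, and we do not treat the orthogonal and symplectic models.

\paragraph{Idea of the proof.}
We start with all channels attached to external leads and close them one at a time with random phases. On average, one closing acts on the transmission probabilities as a star--mesh transformation. The analogue for $H^{2|2}$ is used by Poudevigne \cite{Pou}, and Sabot \cite{Sab} found the same drift for the Anderson model with Cauchy potential. The quantum network thus performs an unbiased randomized Gaussian elimination. We control its error by a matrix martingale, following Kyng and Sachdeva \cite{KS}; see also \cite{CKK} for directed networks. The error is small if the network satisfies a three-dimensional Sobolev inequality and no single transmission probability is large. We show that the second property improves as the leads become sparse.

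In infinite volume these conditions fail in rare regions. We count such regions as in the multiscale analysis of localization \cite{vDK}, and repair them temporarily by the resampling of Moser and Tardos \cite{MT}. On a much larger scale, undoing the repair is a perturbation of small rank. An inequality valid for every unitary matrix shows that it can be absorbed by closing a few well chosen leads.

\section{Model and main result}

\subsection{The model}
Supermatrices act on $\C^{1|1}\oplus\C^{1|1}$, and $\STr$ counts bosonic entries with a plus sign. Let $\Lambda=\operatorname{diag}(1,-1)$ in this decomposition. The target $U(1,1|2)/U(1|1)\times U(1|1)$ is the orbit of $\Lambda$. It has the coordinates
\[
Q=\begin{pmatrix}1&Z\\ \tilde Z&1\end{pmatrix}\Lambda\begin{pmatrix}1&Z\\ \tilde Z&1\end{pmatrix}^{-1},\qquad
Z=\begin{pmatrix}z&\xi_1\\ \xi_2&w\end{pmatrix},\quad
\tilde Z=\begin{pmatrix}\bar z&\xi_3\\ \xi_4&-\bar w\end{pmatrix},
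\]
where $|z|<1$, $w\in\C$ and the $\xi_i$ are Grassmann variables. Its base is the product of a hyperbolic plane and a sphere. Let $DQ$ be the invariant Berezin integral, normalized by $\int DQ\,\SDet(1-\tilde ZZ)^N=1$; this condition does not depend on $N\ge2$. Let $Q^\theta$ be the hyperbolic rotation of $\Lambda$ given by $Z=\tilde Z=\operatorname{diag}(\tanh\theta,0)$.

On a box or a torus, take disjoint nonempty vertex sets $V_0,V_1$. Fix $Q_x=\Lambda$ on $V_0$ and $Q_x=Q^\theta$ on $V_1$, and define
\begin{equation}\label{Z}
\cZ(\theta)=\int\prod_{x\notin V_0\cup V_1}DQ_x\;\exp\Big(-\frac\beta4\sum_{x\sim y}\STr Q_xQ_y\Big),
\end{equation}
the sum being over edges. Lemma \ref{network} below shows that $0\le\cZ\le\cZ(0)=1$. We use two geometries.

In the box $[-\ell,\ell]^d$, let $V_0$ be the boundary and $V_1=\{0\}$, and denote \eqref{Z} by $\cF_\ell(\theta)$. This is the density of the marginal of $Q_0$ with respect to $DQ$, known as the order parameter function \cite{MF}. An invariant marginal has $\cF\equiv1$.

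In the torus of side $\ell$, let $V_0=\{0\le x_1<\ell/4\}$ and $V_1=\{\ell/2\le x_1<3\ell/4\}$, and denote \eqref{Z} by $\cZ_\ell(\theta)$. The stiffness is $-\cZ_\ell''(0)$.

\subsection{The main result}

\begin{theorem}\label{main}
Let $d\ge3$. There are $\beta_0,c_1,c_2>0$, depending only on $d$, such that the following holds for $\beta\ge\beta_0$.
\begin{enumerate}
\item[(a)] For all $\ell\ge1$ and $\theta>0$, we have $\cF_\ell(\theta)\le\beta^{-c_1}\coth^2\theta$.
\item[(b)] For every power of two $\ell\ge\ell_0(\beta)$ and all $\theta$,
\[
\cZ_\ell(\theta)\le\frac1{1+c_2\beta\ell^{d-2}\sinh^2\theta}+\frac1\ell,\qquad -\cZ_\ell''(0)\ge c_2\beta\ell^{d-2}.
\]
\end{enumerate}
\end{theorem}

At high temperature the boundary condition is forgotten, so there is a phase transition.

\begin{theorem}\label{small}
For every $d$ and all sufficiently small $\beta$, we have $1-\cF_\ell(\theta)\le2^{1-\ell}|\sinh\theta|^{1/2}$.
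\end{theorem}

\subsection{Plan of the paper}
Sect.~\ref{s3} replaces the sigma model by a network with finitely many relevant channels per vertex. Sect.~\ref{s4} shows that many leads can be closed in a network without defects. Sect.~\ref{s5} formulates local conditions that imply the hypotheses of Sect.~\ref{s4}. Sect.~\ref{s6} proves by induction that these conditions are likely on every scale. The theorems are deduced in Sect.~\ref{s7}. The supersymmetric computation is in the appendix.

\paragraph{Notation.}
Constants $C,c$ may change from line to line. They depend on $d$ and on exponents that have been fixed, never on $\beta$, $n$ or the scale. Distances are in the sup norm, and $B(x,r)$ is a ball. For a matrix, $\|\cdot\|$ is the operator norm, $\|\cdot\|_p$ the $\ell^p$ norm of its entries, and $\circ$ the entrywise product. Except in Sects.~\ref{s31}--\ref{s32}, the appendix and the proof of Theorem \ref{small}, $\beta$ is large.

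\section{Reorganizing the problem}\label{s3}

\subsection{Closing a channel}\label{s31}
Let $S$ be a unitary matrix indexed by a finite set of \emph{open channels}. \emph{Closing} a subset $Y$ with a unitary $U$ means replacing $S$ by the unitary matrix
\[
S_{Y^cY^c}+S_{Y^cY}U(1-S_{YY}U)^{-1}S_{YY^c}.
\]
Closings commute. Our $U$ always has a law invariant under multiplication by phases, so the inverse exists almost surely. With $zU$ in place of $U$, the result is a bounded holomorphic function of $|z|<1$. Hence entries of $S$ are martingales under closing, and positive powers of norms of blocks are submartingales.

Define conductances $g_{xy}=|S_{xy}|^2$ for $x\ne y$, and $g_{xx}=0$. Put
\[
g_x=1-|S_{xx}|^2=\sum_yg_{xy}=\sum_yg_{yx},\qquad g(Y,Y')=\sum_{y\in Y,\,z\in Y'}g_{yz}.
\]
For real functions let $\cE(f,f')=\sum_{x,y}g_{xy}f_x(f'_x-f'_y)$. This form is not symmetric, but
\[
\cE(f):=\cE(f,f)=\frac12\sum_{x,y}g_{xy}(f_x-f_y)^2=\frac12\|fS-Sf\|_2^2 .
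\]
Let $\cV_x(f)=\min_c\sum_y(g_{xy}+g_{yx})(f_y-c)^2$. Then $\sum_x\cV_x(f)\le4\cE(f)$.

A function $f$ on a subset $O'$ of the channels has harmonic extensions $f^\pm$, defined by $\cE(\varphi,f^+)=\cE(f^-,\varphi)=0$ for all $\varphi$ vanishing on $O'$. They obey the maximum principle. The \emph{Schur complement} on $O'$ is $\bar\cE(f,f')=\cE(f^-,f'^+)$, and $\bar\cE(f)=\cE(f^\pm)$. Its conductances $\bar g$ are the jump rates of the walk with rates $g$, watched on $O'$.

\begin{lemma}\label{one}
Close the channel $x$ with a uniform phase $u$, and mark the new quantities by a prime. If $g_x=0$, nothing else changes. Otherwise
\begin{equation}\label{close}
S'_{yz}=S_{yz}+\zeta S_{yx}S_{xz},\quad \zeta=\frac u{1-uS_{xx}},\quad \E\zeta=0,\quad\E|\zeta|^2=\frac1{g_x},\quad|\zeta|\le\frac2{g_x}.
\end{equation}
\begin{enumerate}
\item[(a)] $\E\cE'$ is the Schur complement of $\cE$ on the remaining channels. If $g_x\ge\frac14$, then $\Delta=\cE'-\E\cE'$ satisfies $|\Delta(f,f')|\le C\sqrt{\cV_x(f)\cV_x(f')}$.
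\item[(b)] The conductance $g(Y,Y^c)$ across a partition of the open channels is a supermartingale.
\item[(c)] If $x\notin Y\cup Y'$, then $\exp(-c\|S_{YY'}\|_2^2)$ is a supermartingale.
\end{enumerate}
\end{lemma}

\begin{proof}
The moments of $\zeta$ follow from its power series. Thus $\E g'_{yz}=g_{yz}+g_{yx}g_{xz}/g_x$, which is the Schur complement. Next, $\cE'(f,f')=\sum_y f_yf'_y-\sum_{y,z}f_y|S'_{yz}|^2f'_z$. Insert \eqref{close}. Since $S$ is a contraction, the random terms are at most $C(\sum_y g_{yx}f_y^2)^{1/2}(\sum_z g_{xz}f_z'^2)^{1/2}$. Constants may be subtracted from $f$ and $f'$ beforehand, which gives (a).

If $x\in Y$, the mean change of $g(Y,Y^c)$ is $g(x,Y^c)(g(Y,x)/g_x-1)\le0$. The case $x\notin Y$ is the same.

For (c) put $\mu=\|S_{Yx}\|_2\|S_{xY'}\|_2\le g_x$. The increment $X$ of $\|S_{YY'}\|_2^2$ satisfies $|X|\le4|\zeta|\mu\le8$ and $\E X=\E|\zeta|^2\mu^2$. So $\E X^2\le16\,\E X$, and $\E e^{-cX}\le1$ for small $c$.
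\end{proof}

\subsection{The scattering network}\label{s32}
Give each edge $n\ge\beta$ pairs of channels, each pair having one channel at either endpoint. On each pair let $S$ be the real rotation whose off-diagonal entries have square $\beta/n$. Close every vertex outside $V_0\cup V_1$ with an independent Haar unitary acting on all its channels. Let $t$ be the block of the resulting matrix with rows at $V_1$ and columns at $V_0$.

\begin{lemma}\label{network}
$\cZ(\theta)=\lim_{n\to\infty}\E\det(1+\sinh^2\theta\;tt^*)^{-1}$.
\end{lemma}

This is proved in the appendix. Since the determinant is at least $1+\sinh^2\theta\,\|t\|_2^2$, we need lower bounds on $\|t\|_2^2$ that are uniform in $n$.

\subsection{Reduction to finitely many channels}
A vertex can be closed in steps: rotate its rows and its columns by independent Haar unitaries, close one channel with a uniform phase, and repeat. In the next lemma $x$ stands for the set of open channels of a vertex.

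\begin{lemma}\label{reduce}
Let $\Gamma=g(x,x^c)$ and $k_0\ge(1+\Gamma)^{1+1/d}$. Close $x$ in steps until at most $k_0$ channels are left. For each $Y\subset x^c$, both $g(Y,x)$ and $g(x,Y)$ change by at most a factor $2$, except with probability $C\exp(-k_0^c)$.
\end{lemma}

\begin{proof}
Put $X=g(Y,x)$ and $\epsilon=1/(10d)$. With $k$ channels left, the directions being closed are independent uniform unit vectors $v,w\in\C^k$. With $P=1-ww^*$, the block $S_{Yx}$ becomes $S_{Yx}P+\zeta(S_{Yx}w)(v^*S_{xx}P)$. Averaged over the phase, the change of $X$ is
\[
-\frac{\|S_{Yx}w\|_2^2\,\|v^*S_{xx^c}\|_2^2}{1-|v^*S_{xx}w|^2}.
\]
For any matrix $M$ we have $\|Mv\|_2^2\le k^{\epsilon-1}\|M\|_2^2$, except with probability $Ce^{-ck^\epsilon}$. Outside such exceptional events $|\zeta|\le2$, and the increment of $X$ is at most $Ck^{\epsilon-1}X$ in modulus. Its phase average is at most $Ck^{2\epsilon-2}\Gamma X$ in modulus, as long as $g(x,x^c)\le2\Gamma$. Now $(1+\Gamma)\sum_{k>k_0}k^{2\epsilon-2}\le Ck_0^{-c}$. Apply Azuma's inequality to $\log X$, for the given $Y$ and for $Y=x^c$. Rows are treated in the same way.
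\end{proof}

Let $s$ be the power of two with $s^{d-1}\le\beta<(2s)^{d-1}$, and let $n\ge m:=s^d$. A vertex is \emph{reduced} when $m$ of its channels are left and have been rotated once more. Closing these with independent uniform phases completes its Haar closing.

We identify the $m$ channels of each vertex with a cube of side $s$ in a finer lattice. From now on \emph{sites} are channels, distances refer to this lattice, and $\T$ is a torus of sites. A box used as a domain is rounded to a union of vertices. All the rotations and phases used to close a vertex are its \emph{data}.

Let $S^0$ be the matrix on $\T$ obtained by reducing every vertex. For a box $\sB$, define $S^{0,\sB}$ in the same way, after replacing the rotations on the edges leaving $\sB$ by the identity. It depends only on the data in $\sB$. We extend it by zero.

\begin{lemma}\label{background}
If $x\in\sB$ is at distance $\rho\ge s^{5d}$ from $\sB^c$, then row $x$ and column $x$ of $S^0-S^{0,\sB}$ have mean square norm at most $e^{-\rho^{1/4}}$.
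\end{lemma}

\begin{proof}
We treat the column. Call the squared norm of its part at a vertex $z$ the flux into $z$, and let $|z|$ be the distance of $z$ from $x$, counted in vertices. Let $\alpha_z$ be the mean flux into $z$ when all vertices are reduced, and $\alpha_z'$ the mean flux when all but $z$ are. Let $\phi(i)$ be the mean flux into $\{|z|\ge i\}$ when only the vertices with $|z|<i$ are reduced. In this last state only the layer $|z|=i$ receives any of it. Fluxes into the remaining channels are submartingales with sum one, so
\[
\Theta(i):=\sum_{|z|\ge i}\alpha_z\le\phi(i)\le\sum_{|z|=i}\alpha'_z .
\]

Put $h=\lfloor(\rho/4s)^{1/3}\rfloor\ge m$. When all vertices but $z$ are reduced, $g(z,z^c)\le h$ except with probability $e^{-ch}$, by Lemma \ref{one}(c) applied to the block $S_{zz}$. On this event, closing $z$ down to at most $h^2$ channels keeps half of its flux with probability at least $\frac12$, by Lemma \ref{reduce}. After a rotation, $m$ of these channels carry on average a fraction at least $h^{-2}$, and closing the others increases their mean flux. Thus $\alpha_z\ge ch^{-2}(\alpha_z'-e^{-ch})$. For $i\le h^3$ this gives
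\[
\Theta(i)-\Theta(i+1)\ge ch^{-2}(\phi(i)-e^{-ch})\ge ch^{-2}(\Theta(i)-e^{-ch}).
\]
Hence $\Theta(h^3)$, and then $\phi(h^3)$, are at most $Ce^{-ch}$.

Let $\psi$ be the part of the column in $\{|z|<h^3\}$ when only these vertices are reduced. It is the same for $\T$ and for $\sB$. By the martingale property, either final column is at mean square distance $\E(1-\|\psi\|_2^2)=\phi(h^3)$ from $\psi$.
\end{proof}

\subsection{Leads and Green's functions}
Let $u_x$ be the remaining phase at the site $x$. Keep a set $O$ of sites open, called \emph{leads}, and close the others. The resulting matrix $S$ is the restriction to $O$ of
\[
G=H^{-1},\qquad H=(S^0)^*-\operatorname{diag}(u_x1_{x\notin O}).
\]
Closing a lead $x$ adds $\zeta G_{yx}G_{xz}$ to $G_{yz}$, for all sites $y,z$. Define $H^\sB$ and $G^\sB$ on $\sB$ in the same way.

A random set $O$ is \emph{admissible} if each event $\{O=Y\}$ does not depend on the phases in $Y$. The \emph{configuration} consists of $O$ and of all randomness except the phases in $O$. Given the configuration, these phases are independent and uniform. A subset of $O$ determined by the configuration is again admissible. All our lead sets are admissible.

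We work at a large scale $L$. The side of $\T$, the ranges, and the inverses of small parameters lie between fixed positive powers of $L$. A statement holds \emph{with high probability} (w.h.p.) if it fails with probability $O(L^{-p})$ for every $p$. A quantity is \emph{negligible} if for every $p$ it is w.h.p.\ at most $L^{-p}$. It is \emph{tame} if for every $p$ there is $C$ such that it exceeds $L^C$ with probability $O(L^{-p})$. These notions allow union bounds over polynomially many cases, and a tame quantity times a negligible one is negligible. When hypotheses hold only on an event, the conclusions are asserted on that event. A matrix has \emph{range} $R$ if its entries at distance at least $R$ are negligible.

For $x\in\sB$ the resolvent identity reads
\begin{equation}\label{gri}
1_{y\in\sB}G^\sB_{xy}-G_{xy}=\sum_{v\in\sB}\sum_wG^\sB_{xv}(H-H^\sB)_{vw}G_{wy}.
\end{equation}
Let $R\ge s^{6d}$. By Lemma \ref{background}, $(H-H^\sB)_{vw}$ is negligible unless both $v$ and $w$ are within $R/10$ of the boundary of $\sB$.

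\begin{lemma}\label{local}
\begin{enumerate}
\item[(a)] The entries of $G$ and $G^\sB$ are tame.
\item[(b)] If $G$ has range $R$, then $G^\sB-G$ is negligible in the rows and columns at distance at least $2R$ from $\sB^c$.
\item[(c)] Let $H,H'$ be two such operators on $\T$, with $H-H'$ negligible outside $\cD\times\cD$, where $|\cD|\le k$. If $G'$ has range $R$, then $G-G'$ is negligible in the rows and columns at distance at least $R$ from $\cD$, and $G$ has range $20(k+1)R$.
\end{enumerate}
\end{lemma}

\begin{proof}
If only $x$ and $y$ are open, then $|G_{xy}|\le1$. Closing either of them multiplies $G_{xy}$ by $(1-ur)^{-1}$ with $|r|\le1$. So $\E|G_{xy}|^{1/2}\le C$ when all sites are closed. By subharmonicity this also bounds the mean for admissible $O$, which proves (a). Part (b) follows from \eqref{gri} and its transposed version.

The first claim of (c) follows from $G-G'=G'(H'-H)G=G(H'-H)G'$. If $|x-y|\ge20(k+1)R$, there is a box $\sB$ centered at $x$, of radius at most $|x-y|/2$, whose boundary stays at distance $2R$ from $\cD$. The factors $G_{wy}$ that matter in \eqref{gri} are then negligible.
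\end{proof}

\section{Closing many leads}\label{s4}

An \emph{$a$-net} is a set with mutual distances at least $a/2$ that comes within $2a$ of every site. We write $\nabla$ for the nearest neighbor gradient on $\T$.

\begin{theorem}\label{thin}
Let $\delta=\kappa^{1/100}$. Assume that the network on the lead set $O$ satisfies
\begin{equation}\label{hyp}
g_x\ge\tfrac12,\qquad g_{xy}\le\kappa,\qquad\min_c\|f-c\|_6^2\le\delta^{-1}\cE(f)
\end{equation}
for all $x,y,f$. Let $O'\subset O$ be determined by the configuration, with $|O'|\ge1/\kappa$, and close $O\setminus O'$. Then w.h.p.:
\begin{enumerate}
\item[(a)] $g'_x\ge g_x-2\delta$ on $O'$, and every $f$ on $O'$ has an extension $\hat f$ to $O$ with $\|\hat f\|_\infty=\|f\|_\infty$ and $(1-\delta)\cE(\hat f)\le\cE'(f)$.
\item[(b)] Assume also that $G$ has range $R\ge\max(1/\kappa,s^{6d})$, and that every $f$ on $O$ has an extension $F$ to $\T$ with $\|\nabla F\|_2^2\le R\,\cE(f)$. If $O'$ is an $a$-net with $|O'|\ge a\ge R^{40d}$, then $g'_{xy}\le a^{-1/(200d)}$ and $G'$ has range $a^{8d}$.
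\end{enumerate}
\end{theorem}

The proof takes up this section. In case (b) put $b_1=a^{1/(8d)}\ge R^5$, and choose a maximal $b_1$-separated set $O''$ with $O'\subset O''\subset O$. Otherwise let $O''=O'$. We close $O\setminus O''$ in a first stage and $O''\setminus O'$ in a second. Each stage has $T|\T|$ steps. In each step we pick a uniform site of $\T$ and close it if it is open and belongs to that stage. To reach a prescribed failure probability $L^{-p_0}$ we take $T=\lceil C(p_0)\log L\rceil$, so that both stages are completed outside an event of that probability.

Let $O_t$ and $\cE_t$ be the lead set and the form after $t$ steps. Let $\bar\cE_t$ be the Schur complement of the initial form on $O_t$, with conductances $\bar g$.

\subsection{The classical network}

\begin{lemma}\label{classical}
At all times $\bar g_{xy}\le\kappa^{1/8}$ and $\bar g_x\ge g_x-\kappa^{1/8}$. In case (b), let $b=b_1$ in the first stage and $b=a$ in the second. Then $\bar g$ has range $b^{d+2}$, and in the second stage $\bar g_{xy}\le b_1^{-1/12}$.
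\end{lemma}

\begin{proof}
Here $g$ denotes the initial network. Let $h(z)$ be the probability that the walk from $z$ enters $O_t$ at $y$. Then $\sum_zg_{xz}h(z)$ equals $\bar g_{xy}$ for $x\ne y$, and $g_y-\bar g_y$ for $x=y$. Since $\cE(h)=\bar g_y\le1$, we have $\|h-c\|_6\le\delta^{-1/2}$ for some $c$. As $h$ vanishes on $O'\setminus\{y\}$, also $|c|\le C\delta^{-1/2}|O'|^{-1/6}$. H\"older's inequality gives $\sum_zg_{xz}h(z)\le C\kappa^{1/6}\delta^{-1/2}\le\kappa^{1/8}$.

In case (b), every initial lead is within $2b$ of $O_t$. Summing along lattice paths, a function vanishing on $O_t$ satisfies $\|f\|_2^2\le Cb^{d+1}R\,\cE(f)$. So, up to a negligible probability, the walk enters $O_t$ by time $b^{d+1}R^2$, after at most twice as many jumps, all shorter than $R$. This gives the range.

Suppose that $\bar g_{xy}=\eta>b_1^{-1/12}$ in the second stage. A walk from $x$ to $y$ with jumps shorter than $R$ visits each of $b_1/(2R)$ disjoint shells of width $R$ around $y$. By the Markov property each shell contains a lead with $h\ge\eta/2$. Thus $(\eta/2-|c|)^6\,b_1/(2R)\le\delta^{-3}\le R$. This forces $\eta\le Cb_1^{-1/10}$, a contradiction.
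\end{proof}

\subsection{The fluctuations}
From now on $g$ denotes the current network. Let $\tau$ be the first time at which $\max g_{xy}>\kappa^{1/9}$, or at which the following fails for some $f,f'$:
\begin{equation}\label{compare}
|\cE_t(f,f')-\bar\cE_t(f,f')|\le\delta\sqrt{\bar\cE_t(f)\bar\cE_t(f')}.
\end{equation}
Before $\tau$ we have $g_x\ge\frac14$ and $\|g-\bar g\|\le4\delta$, and the Sobolev inequality in \eqref{hyp} holds with constant $2/\delta$. By H\"older's inequality,
\begin{equation}\label{lever}
\cV_x(f)\le C(\max g_{yz})^{1/3}\min_c\|f-c\|_6^2\le\epsilon\,\cE_t(f),\qquad\epsilon:=\kappa^{1/40}.
\end{equation}

\begin{lemma}\label{fluct}
W.h.p.\ \eqref{compare} holds for all $t\le\tau$.
\end{lemma}

\begin{proof}
Fix a time $k$ and condition on $O_k$. Within each stage, the leads outside $O_k$ are then closed in uniformly random order. For $t\le k\wedge\tau$ let $\mathcal B_t$ be the Schur complement of $\cE_t$ on $O_k$. Then $\mathcal B_0=\bar\cE_k$ and $\mathcal B_k=\cE_k$. Represent bilinear forms by matrices in an orthonormal basis for the quadratic form $\bar\cE_k$, modulo constants. Stop also when $\|\mathcal B_t-\mathcal B_0\|>\delta$.

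Let $f^\pm$ be the harmonic extensions from $O_k$ for $\cE_t$. Taking the Schur complement at the next closed lead $x$ changes neither them nor $\mathcal B_t$. Adding the error $\Delta$ of Lemma \ref{one} changes $f'^+$ by a function $v$ that vanishes on $O_k$, and
\[
\cE_{t+1}(v)=-\Delta(v,f'^+),\qquad(\mathcal B_{t+1}-\mathcal B_t)(f,f')=\Delta(f^-,f'^+)+\Delta(f^-,v).
\]
Since $\cV_x(f)$ does not involve $f_x$, \eqref{lever} and Lemma \ref{one}(a) give $\cV_x\le2\epsilon\cE_{t+1}$. The first identity then yields $\cV_x(v)\le C\epsilon^2\cV_x(f'^+)$. Moreover
\[
\cV_x(f^\pm)\le2\epsilon\bar\cE_k(f),\qquad\sum_x\cV_x(f^\pm)\le8\bar\cE_k(f).
\]

Suppose $x$ is uniform among $i$ leads. The term $\Delta(f^-,f'^+)$ is centered and has norm at most $C\epsilon$. Its left and right conditional variances are at most $C\epsilon/i$. The term $\Delta(f^-,v)$ obeys the same bounds, except that it has a conditional mean, of norm at most $C\epsilon/i$. The sum of $1/i$ over all closings is at most $C\log L$.

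The matrix Freedman inequality \cite[Cor.~1.3]{Tro} states that a martingale of $N\times N$ matrices, with increments of norm at most $\epsilon'$ and both predictable variations of norm at most $v'$, ever moves by $\delta'$ with probability at most $2N\exp(-\delta'^2/(2v'+2\epsilon'\delta'/3))$. Since $\delta^2/\epsilon=\kappa^{-1/200}$, the lemma follows by a union bound over $k$.
\end{proof}

\subsection{Size and range of the conductances}
For a weight $\omega(y,z)\ge0$ and an integer $p\ge2$, put $X=\|\omega\circ g\|_p^p$. Before $\tau$, $\zeta$ is centered and bounded, so
\[
\E|v+\zeta w|^{2p}\le|v|^{2p}+C_p(|v|^{2p-2}|w|^2+|w|^{2p}).
\]
Summing over the entries and over the choice of the closed lead, the conditional mean increment of $X$ satisfies
\begin{equation}\label{drift}
|\T|\,\E(X_{t+1}-X_t)\le C_p(X^{1-1/p}Y+Y^p),\qquad Y=\|\omega\circ g^2\|_p,
\end{equation}
where $g^2$ is the matrix square.

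\paragraph{Size.}
Take $\omega=\min(|y-z|/\lambda,1)$, and suppose $\bar g_{yz}\le\eta$ on the time interval considered. Interpolating the bounds for $g-\bar g$ on $\ell^2$ and $\ell^\infty$, we get
\[
\|gw\|_p\le C\delta^{2/p}\|w\|_p+\eta^{1-1/p}\|w\|_1,
\]
and the same for the transpose. The triangle inequality for $\omega$ gives $Y\le C\delta^{2/p}X^{1/p}+2|\T|^{1/p}\eta^{1-1/p}$. By Young's inequality the right side of \eqref{drift} is at most $X/T+CT^p|\T|\eta^{p-1}$. For the process stopped at $\tau$, this gives
\begin{equation}\label{size}
\E X_{\rm end}\le C\big(\E X_{\rm start}+T^{p+1}|\T|\eta^{p-1}\big).
\end{equation}
Use this with $\lambda=1$, $\eta=\kappa^{1/8}$ and $X_0\le|\T|\kappa^{p-1}$. Since $p$ is arbitrary, Markov's inequality shows that w.h.p.\ no entry exceeds $\kappa^{1/9}$ at time $\tau$. Together with Lemma \ref{fluct}, w.h.p.\ $\tau$ does not occur. Part (a) follows from \eqref{compare} and Lemma \ref{classical}, with $\hat f=f^+$.

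\paragraph{Range.}
Let $\rho=b^{2d}$, and let $g^{\rm far}$ be the part of $g$ at distances greater than $\rho$. The function $\phi(x)=\prod_i(1-|x_i|/\rho)_+$ is positive definite, so entrywise multiplication by $\phi(y-z)$ is a contraction in operator norm. (If $2\rho$ exceeds the side of $\T$, then $g^{\rm far}=0$.) Hence, before $\tau$,
\[
\|g^{\rm far}\|\le\|(1-\phi)\circ g\|\le2\|g-\bar g\|+\|(1-\phi)\circ\bar g\|\le C\delta .
\]
Take $p=2$ and $\omega=(\nu+|y-z|/\rho)^\nu$ with a large integer $\nu$. Entrywise,
\[
\omega\circ g^2\le(\omega\circ g)\tilde g+\tilde g(\omega\circ g),\qquad\tilde g=eg+2^\nu g^{\rm far},
\]
and $\|\tilde g\|\le3$ for large $L$. So \eqref{drift} gives $\E X\le C_\nu e^{CT}|\T|$, where the constant in the exponent does not depend on $\nu$. Taking $\nu$ large shows that $g$ has range $\rho^2$ throughout the stage.

In particular $g$ has range $a^{1/2}$ at the end of the first stage. Apply \eqref{size} to the second stage, with $\lambda=a$, $\eta=b_1^{-1/12}$ and $\E X_{\rm start}\le C|\T|a^{-p/2}$. On $O'$ the weight is at least $\frac12$. Thus w.h.p.\ $g'_{xy}\le b_1^{-1/13}\le a^{-1/(200d)}$.

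\paragraph{The other sites.}
Let $\rho=a^{2d}$ and $\omega=(1+|y-z|/\rho^3)^\nu$. This weight is submultiplicative, and w.h.p.\ $\sum_yg_{xy}\omega(x,y)\le2g_x$ at all times. Stop if this fails. For any site $z$ put $X^z=\sum_{y\in O_t}|G_{zy}|^2\omega(z,y)$. Closing $x$ adds $|G_{zx}|^2g_{xy}/g_x$ to $|G_{zy}|^2$ on average. So the mean increment of $X^z$ is at most $X^z/|\T|$. Therefore, outside an event of probability $O(L^{-p_0})$, all $X^z$ stay below a power of $L$ that does not depend on $\nu$. The same holds for columns.

Each closing changes $G_{zz'}$ by at most $C|G_{zx}G_{xz'}|$, hence by at most such a power of $L$ times $\omega(z,z')^{-1/2}$. This is negligible for $|z-z'|\ge\rho^4$. Theorem \ref{thin} is proved.\qed

\section{Local conditions}\label{s5}

\subsection{Scales, good sites and leads}
Let $q\in(1,2)$ be the absolute constant of Lemma \ref{clean} below, and fix an integer $c_3\ge2\cdot10^5d^2/(q-1)$. Starting from $a_0=1$ and $r_0=s^{6d}$, define
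\[
L_j=r_j^{200d},\qquad a_j^*=L_j^{c_3},\qquad a_{j+1}=(a_j^*)^{400d^2},\qquad r_{j+1}=a_{j+1}^{10d}.
\]
All these are powers of two, and $L_{j+1}=L_j^{c_4}$ for an integer $c_4$. Put
\begin{gather*}
J=2c_4,\qquad\kappa_j=r_j^{-1/(4000d^2)},\qquad\delta_j=\kappa_j^{1/100},\qquad K_j=\delta_j^{-1/3},\\
\gamma_j=1-\delta_0-10\sum_{i<j}\delta_i,\qquad\sigma_j=c_5s\prod_{i<j}(1-10\delta_i),
\end{gather*}
where $c_5\in(0,1)$ is chosen in Sect.~\ref{first}. Thus $\gamma_j\ge1-12\delta_0$ and $\sigma_j\ge c_5s/2$.

The \emph{cells} of level $j$ are the cubes $c+[-a_j/2,a_j/2)^d$ with $c\in a_j\Z^d$. The lead set $O_j$ will have at most one lead $y_c$ in each cell, within $a_j/4$ of $c$. For $f$ on $O_j$, let $f^\sharp$ be equal to $f(y_c)$ on the cell of $c$, and let $\lat(f)=\sum_{c\sim c'}(f(y_c)-f(y_{c'}))^2$, summed over neighboring cells. Let $k_r$ be the uniform probability on $[0,r)^d$, and $\partial_1$ the first component of $\nabla$.

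\begin{definition}
A site $x$ is \emph{$j$-good} if the following holds for the leads $O_j$. We omit the index $j$, and $g,\cE$ refer to the network in the box $\sB=B(x,4L)$.
\begin{enumerate}
\item[(G1)] Every cell meeting $\sB$ has a lead, and $\sum_{|v-x|\ge r/2}|G^{B(x,r)}_{xv}|\le r^{-2d}$.
\item[(G2)] Every lead $y\in B(x,2L)$ has $g_y\ge\gamma$, and $g_{yz}\le\kappa$ for all $z$.
\item[(G3)] Every $f$ supported in $B(x,2L)$ satisfies
\[
\lat(f)\le K\cE(f),\qquad\sqrt\sigma\,\|k_r*\partial_1f^\sharp\|_2\le\sqrt{\cE(f)}+r\|f\|_\infty .
\]
\end{enumerate}
\end{definition}

Let $O_0$ be the set of all sites. Given $O_j$, put $h_j=(a_j^*)^{10d}$, and call a point \emph{safe} if all sites within $2h_j$ of it are $j$-good. For each $c\in a_{j+1}\Z^d$, take the first safe point among $c+10ih_je_1$, $0\le i\le J$, if there is one. Its lead of level $j$ becomes the lead of level $j+1$ in the cell of $c$.

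Goodness is determined by the configuration, so each $O_j$ is admissible. By induction, membership in $O_j$ depends on the data within distance $L_j$, and $j$-goodness on the data within $6L_j$. The construction applies on every torus whose side is a power of two at least $L_j^2$.

\begin{theorem}\label{induction}
For large $\beta$, all $n\ge m$ and all $j$, any given site fails to be $j$-good with probability at most $L_{j+1}^{-4d}$.
\end{theorem}

\subsection{From local to global}
Fix $j$ and omit it. Put $\sD F=k_L*k_r*\partial_1F$.

\begin{lemma}\label{glue}
Suppose that every site of $\T$ is good. Then w.h.p.\ $G$ has range $r^2$, and the network on $\T$ has $g_x\ge\gamma-\delta$ and $g_{xy}\le2\kappa$. Moreover, for every $f$,
\begin{align}
\min_c\|f-c\|_6^2&\le CK^2\cE(f),\label{gl1}\\
\|\nabla f^\sharp\|_2^2&\le r^{36d}\cE(f),\label{gl2}\\
(1-\delta)\sigma\|\sD f^\sharp\|_2^2&\le\cE(f).\label{gl3}
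\end{align}
\end{lemma}

\begin{proof}
For $|x-y|>2r$, (G1) and \eqref{gri} give $|G_{xy}|\le\frac12\max_{|w-x|\le2r}|G_{wy}|$ up to a negligible error. Iteration and tameness give the range. By Lemma \ref{local}(b), (G2) and (G3) hold on $\T$ with negligible changes in the constants. We omit negligible errors below.

\emph{Cuts.} Partition $\T$ into cubes $P$ of side $\lambda=r^6$, and write $iP$ for concentric dilates. For a set $Y$ of leads, let $\partial Y$ be the set of pairs of neighboring cells that it separates. Let $g_P(Y)$ be the total conductance, in both directions, between $Y$ and $Y^c$ inside $5P$. Choose a $C/\lambda$-Lipschitz cutoff $\chi$, equal to $1$ on $3P$ and to $0$ outside $4P$. Let $Y_P$ be whichever of $Y,Y^c$ has fewer leads in $5P$. The isoperimetric inequality in a cube gives $|Y_P\cap5P|\le C\lambda|\partial Y\cap5P|$. Apply (G3) to $\chi1_{Y_P}$:
\[
|\partial Y\cap2P|\le CKg_P(Y)+CK\frac{r^4}{\lambda^2}|Y_P\cap5P|\le CKg_P(Y)+\frac Cr|\partial Y\cap5P| .
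\]
Multiply by weights $w_P$ that differ by at most a factor $2$ on adjacent cubes, and sum. The last term is absorbed, so
\begin{equation}\label{cut}
\sum_Pw_P|\partial Y\cap2P|\le CK\sum_Pw_Pg_P(Y).
\end{equation}

With $w_P=1$ we get $\min(|Y|,|Y^c|)^{2/3}\le CKg(Y,Y^c)$. Here we use $d\ge3$. Subtract a median from $f$, and apply this to the level sets of $f_+^4$ and $f_-^4$. The Cauchy--Schwarz inequality gives $\|f_\pm\|_6^4\le CK\sqrt{\cE(f)}\,\|f_\pm\|_6^3$, which is \eqref{gl1}.

Next let $c\sim c'$, and take $w_P=2^{-\operatorname{dist}(P,c)/\lambda}$. Let $Y$ be the set of leads reachable from $y_c$ inside $B(c,r^7)$ along edges with $g_{yz}+g_{zy}\ge r^{-20d}$. The right side of \eqref{cut} is at most $CKr^{-6d}<1$, so $y_{c'}\in Y$. Each path obtained in this way has at most $Cr^{7d}$ edges, and each edge lies on at most $Cr^{7d}$ of the paths. Hence $\lat\le Cr^{34d}\cE$. Since $\|\nabla f^\sharp\|_2^2=a^{d-1}\lat(f)$, this gives \eqref{gl2}.

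\emph{Folding.} For \eqref{gl3} we must localize without losing a constant factor. Let $o(x)$ be the oscillation of $f^\sharp$ on $B(x,r)$. Then $|k_r*\partial_1f^\sharp|\le o$, and $\|o\|_2^2\le r^{40d}\cE(f)$ by \eqref{gl2}. For any cube $P$ of side $L$, put
\[
\cE_P=\frac12\sum_{y\in P}\sum_zg_{yz}(f_y-f_z)^2,\qquad\Theta_P=\cE_P+\sum_{x\in P}o(x)^2,
\]
and scale $f$ so that $\Theta_P=|P|$. Let $\psi$ be a triangle wave with slopes $\pm1$, values in $[0,L^{1/4}]$ and uniformly random phase. Let $\chi$ be an $L^{-1/2}$-Lipschitz cutoff supported in $P$, equal to $1$ outside a boundary layer of width $2L^{1/2}$. The function $f_*=\chi\,\psi(f)$ satisfies
\[
\sqrt{\cE(f_*)}+2r\|f_*\|_\infty\le\sqrt{\cE_P}+Cr^2L^{-1/4}\sqrt{|P|}.
\]

At $x\in P$, the functions $k_r*\partial_1f_*^\sharp$ and $k_r*\partial_1f^\sharp$ have the same modulus, with two exceptions: $x$ may be near the boundary layer, or $\psi$ may have a corner between two values of $f^\sharp$ on $B(x,r)$. The latter has probability at most $o(x)L^{-1/4}$. So for some phase there are at most $CL^{-1/4}|P|$ exceptional sites. By Cauchy--Schwarz, the sum of $o$ over them is at most $CL^{-1/8}|P|$. Apply (G3) to $f_*$ and undo the scaling:
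\[
\sqrt{\sigma/|P|}\;\Big|\sum_{x\in P}k_r*\partial_1f^\sharp(x)\Big|\le\sqrt{\cE_P}+Cr^2L^{-1/8}\sqrt{\Theta_P}.
\]
Take the $\ell^2$ norm over all positions of $P$ and divide by $\sqrt{|P|}$. The result is $\sqrt\sigma\|\sD f^\sharp\|_2\le(1+Cr^{2-5d})\sqrt{\cE(f)}$.
\end{proof}

\subsection{The first scale}\label{first}
We show that a site is $0$-good w.h.p., which is Theorem \ref{induction} for $j=0$. Here $G^\sB=S^{0,\sB}$, so (G1) follows from Lemma \ref{background}. Because of the last rotations, every entry is a coordinate of a uniformly rotated vector in $\C^m$ of norm at most one. So w.h.p.\ all entries, including the diagonal ones, have square modulus at most $m^{-9/10}$. This gives (G2).

Let $x\sim y$ be vertices. Initially $g(x,y)=\beta$ and $g(x,x^c)\le2d\beta$. Reduce $x$, then $y$, then the other vertices. Lemmas \ref{reduce} and \ref{one}(c) show that w.h.p.\ $g(x,y)\ge\beta/8$ and $g(x,x^c)\le C\beta$ at the end.

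Since $m\ge cs\beta$, each row of the rotated block $S_{xx}$ has square norm at least $\frac9{10}$ w.h.p., and its direction is uniform. So w.h.p.\ three quarters of its entries have square modulus at least $1/(10m)$. Any two rows share $m/2$ such columns. Let $\bar f$ be the average of $f$ over each vertex. Averaging over the paths of length two through these columns gives $\|f-\bar f\|_2^2\le C\cE(f)$. With $g(x,y)\ge\beta/8$ we obtain
\[
\|f-\bar f\|_2^2+s^{d-1}\sum_{x\sim y}(\bar f_x-\bar f_y)^2\le C\cE(f).
\]
This implies $\lat\le C\cE$. The function $F=k_s*\bar f$ satisfies $\|\nabla F\|_2^2\le C\cE(f)/s$ and $\|f-F\|_2^2\le Cs\,\cE(f)$. The operator $k_r*\partial_1$ has norm at most $2/r$. Hence $\|k_r*\partial_1f\|_2^2\le C\cE(f)/s$, which is the rest of (G3) for small $c_5$.

\section{Removing the defects}\label{s6}

\subsection{An inequality for arbitrary unitary matrices}

\begin{lemma}\label{clean}
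There is $q\in(1,2)$ with the following property. Let $S$ be unitary, and let $S^\flat$ be a contraction of the same size with $|S^\flat_{yy}|\le\frac1{10}$ and $|S^\flat_{yz}|^2\le\kappa$ for $y\ne z$. Put $\Psi=\sum_{y,z}|S_{yz}-S^\flat_{yz}|^{2q}$, and let $\Psi_x$ be the part of this sum with $y=x$ or $z=x$. Close $x$ in $S$, and delete row and column $x$ of $S^\flat$. Then
\[
\E\Psi'\le\Psi-\tfrac18\Psi_x+C\kappa^{q-1}.
\]
\end{lemma}

\begin{proof}
Write $q=1+\epsilon$. We may assume $g_x>0$. Let $p_y=g_{yx}/g_x$ and $p'_z=g_{xz}/g_x$; these are probability vectors. For $\varphi$ holomorphic on the closed unit disc, the Laplacian of $|\varphi|^{2q}$ is $q^2|\varphi|^{2\epsilon}$ times that of $|\varphi|^2$. By Green's formula,
\[
\E|\varphi(u)|^{2q}-|\varphi(0)|^{2q}\le q^2\sup|\varphi|^{2\epsilon}\;\E|\varphi(u)-\varphi(0)|^2 .
\]
Apply this to each entry, using \eqref{close}. The mean increase $I$ of the terms outside $\Psi_x$ satisfies
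\[
I\le q^2g_x\sum_{y,z}p_yp'_zM_{yz}^\epsilon,\qquad M_{yz}=2|S_{yz}-S^\flat_{yz}|^2+8p_yp'_z .
\]
The row and column sums of $M$ are at most $16$. Let $A=(\sum p_y^q\sum p_z'^q)^{1/2}\le1$. By H\"older's inequality, Cauchy--Schwarz and Schur's test,
\[
\sum p_yp'_zM_{yz}^\epsilon\le\Big(\sum(p_yp'_z)^{1+\epsilon/2}\Big)^{1-\epsilon}\Big(\sum(p_yp'_z)^{q/2}M_{yz}\Big)^\epsilon\le16^\epsilon A .
\]
Choose $\epsilon$ with $q^2160^\epsilon\le\frac32$. If $g_x\ge\frac1{10}$, then
\[
I\le\frac34\sum_y(g_{xy}^q+g_{yx}^q)\le\frac78\Psi_x+C\kappa^\epsilon .
\]
If $g_x<\frac1{10}$, then $I\le\frac3{20}$, while $\Psi_x\ge|S_{xx}-S^\flat_{xx}|^{2q}\ge\frac12$.
\end{proof}

\subsection{Proof of Theorem \ref{induction}}
Assume the bound at level $j$, and write $L,\delta,\sigma,a^*$ for the parameters of that level. Work on the torus of side $L_{j+1}^2$. We say that a network has property $E(K,\sigma',v)$ if every $f$ on its leads has an extension $F$ to $\T$ with
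\begin{equation}\label{E}
\|\nabla F\|_2^2\le K\cE(f),\qquad\sqrt{\sigma'}\,\|\sD F\|_2\le\sqrt{\cE(f)}+v\|f\|_\infty .
\end{equation}
By the Sobolev inequality on $\T$, this implies $\min_c\|f-c\|_6^2\le CK\cE(f)$.

\paragraph{Resampling.}
As long as some site is not $j$-good, take the first one and resample all the data within distance $6L$ of it. For a given sequence of centers, the successive failures involve disjoint sets of independent variables. So more than $J$ resamplings are needed with probability at most
\[
(|\T|L_{j+1}^{-4d})^{J+1}\le\tfrac12L_{j+2}^{-4d}.
\]
There are polynomially many sequences of at most $J$ centers. Fix one. The data resampled along it, which we call \emph{repaired}, have the same law as the true data. It suffices to show that, on the event that the procedure ends after exactly this sequence, w.h.p.\ every site is $(j+1)$-good for the true data. We use only the following two consequences of that event: the repaired data are $j$-good everywhere, and each center is within $CL$ of a site that is bad for the true data.

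Let $\cD$ be the set of sites within $8L$ of the centers, so that $|\cD|\le k:=CL^d$. Outside $\cD$ the true and repaired lead sets agree. By Lemma \ref{background}, the two matrices $S^0$ differ negligibly outside $\cD\times\cD$. Every bad site for the true data is within $CL$ of a center. Hence each cell of level $j+1$ has a safe point among its $J+1$ candidates, and $O_{j+1}$ is at distance at least $h_j$ from $\cD$.

\paragraph{Closing leads in the repaired system.}
By Lemma \ref{glue}, Theorem \ref{thin} applies to the repaired system with $\kappa=2\kappa_j$ and $R=L$. Take as the new lead set $O^*=\{y_c:c\in a^*\Z^d\}$, which contains $O_{j+1}$. W.h.p.\ the result has range $(a^*)^{8d}$ and property $E(L,(1-4\delta)\sigma,0)$. It also has $g_x\ge\gamma_j-4\delta$ and $g_{xy}\le\kappa_*:=(a^*)^{-1/(200d)}$. By the choice of $c_3$, $\kappa_*^{q-1}\le L^{-1000d}$.

This system tolerates any $2k'$ further closings, where $k'=L^{303d}$. Indeed, as long as $g_{xy}\le2\kappa_*$ and $g_x\ge\frac12$, a closing changes each entry of $S$ by at most $C\kappa_*$, and changes $S$ by at most $C\kappa_*^{(q-1)/q}$ in the norm $\|\cdot\|_{2q}$. By Lemma \ref{one}(a) and the first inequality in \eqref{lever}, the form differs from the Schur complement by a relative error at most $C\kappa_*^{1/3}L$. So throughout these closings
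\begin{equation}\label{stable}
g_{xy}\le2\kappa_*,\qquad g_x\ge\gamma_j-5\delta,\qquad E(2L,(1-5\delta)\sigma,0)\text{ holds},
\end{equation}
and the total change of the remaining entries is at most $L^{-196d}$ in $\|\cdot\|_{2q}$.

\paragraph{Return to the true data.}
Close the leads in $O^*\cap\cD$, and call the resulting matrix $S^\flat$. Let $S$ be the matrix of the true system with the same leads $O^*\setminus\cD$. This set is admissible for both systems, and their phases on it coincide. Put $\kappa'=L^{-100d}$. As long as some lead has $\Psi_x\ge\kappa'^3$, close the first such lead in both systems, stopping after at most $k'$ steps. The matrix $S^\flat$ in the definition of $\Psi$ is kept fixed, and $S^\flat_t$ denotes the current repaired matrix.

By the resolvent identity, $S_t-S^\flat_t$ has rank at most $k$ up to a negligible error. Its operator norm is at most $2$. So w.h.p., at every step,
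\begin{equation}\label{rank}
\|S_t-S^\flat_t\|_2^2\le5k,\qquad\Psi\le Ck^2 .
\end{equation}
Stop if this fails. By Lemma \ref{clean}, each step lowers $\Psi$ on average by at least $\kappa'^3/10$. From any state, the mean number of further steps is thus at most $Ck^2\kappa'^{-3}\le Ck'L^{-d}$. By repeated use of Markov's inequality, w.h.p.\ the procedure ends before step $k'$ with all $\Psi_x<\kappa'^3$. The true network then has $g_{xy}\le\kappa'$ and $g_x\ge\frac12$.

Each system differs from the repaired system with leads $O^*$ at no more than $k+k'$ sites, up to negligible terms. By Lemma \ref{local}(c), both have range $R=(a^*)^{9d}$ at every step. By the same lemma, the rows and columns of $S_t-S^\flat_t$ at distance $R$ or more from $\cD$ are negligible. For $x\in O_{j+1}$ this gives $\Psi_x\le CL^{-392d}<\kappa'^3$. So no lead of $O_{j+1}$ is closed, and these leads have $g_x\ge\gamma_j-6\delta$.

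We now compare the final forms $\cE$ and $\cE^\flat$. Let $\lambda_x$ be the sum of the square norms of row $x$ and column $x$ of $S_t-S^\flat_t$. Then $\lambda_x\le8$, and $\sum\lambda_x\le10k$ by \eqref{rank}. For every constant $c$,
\begin{equation}\label{forms}
\sqrt{\cE^\flat(f)}\le\sqrt{\cE(f)}+\Big(\sum_x\lambda_x(f_x-c)^2\Big)^{1/2}.
\end{equation}
With $c=0$ the last term is at most $L^d\|f\|_\infty$. Alternatively, choose $c$ with $\|f-c\|_6^2\le CL\cE^\flat(f)$. Since $g_x\ge\frac12$, H\"older's inequality gives
\[
(f_x-c)^2\le4\sum_yg_{xy}(f_x-f_y)^2+4\kappa'^{1/3}\|f-c\|_6^2 .
\]
The sum in \eqref{forms} is then at most $C\cE(f)+Ck\kappa'^{1/3}L\,\cE^\flat(f)$. Hence $\cE^\flat\le C\cE$. By \eqref{stable}, the true network has property $E(CL,(1-5\delta)\sigma,L^d)$.

\paragraph{Closing leads in the true system.}
All the hypotheses of Theorem \ref{thin} now hold for the true system, with $\kappa=\kappa'$, $R=(a^*)^{9d}$, $O'=O_{j+1}$ and $a=a_{j+1}$. W.h.p.\ the final network has
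\[
g_x\ge\gamma_j-7\delta,\qquad g_{xy}\le\kappa_{j+1}^2,\qquad\text{property }E(CL,(1-6\delta)\sigma,L^d),
\]
and $G$ has range $a^{8d}$. Write $r=r_{j+1}=a^{10d}$. Conditions (G1) and (G2) at level $j+1$ follow from Lemma \ref{local}(b).

For (G3), let $F$ be the extension in \eqref{E}. Since $d\ge3$, the effective resistance between any two points of a lattice cube is bounded. Therefore
\[
\lat(f)\le C\|\nabla F\|_2^2\le CL\,\cE(f),\qquad\|f^\sharp-k_L*k_{r_j}*F\|_2\le a^d\|\nabla F\|_2,
\]
where $\lat$ and $f^\sharp$ refer to level $j+1$. The first bound suffices because $K_{j+1}\ge L^2$. The second gives
\[
\|k_r*\partial_1f^\sharp\|_2\le\|\sD F\|_2+2a^{-9d}\|\nabla F\|_2 .
\]
This is the second part of (G3) on $\T$, with $(1-7\delta)\sigma$ in place of $\sigma_{j+1}$ and $L^d\|f\|_\infty$ as the last term. Passing from $\T$ to a box causes only a negligible error. This completes the induction.\qed

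\section{Proof of the theorems}\label{s7}

\begin{proof}[Proof of Theorem \ref{main}(a)]
Let $\cG=\|t\|_2^2$ for the box of radius $\ell$. Now close also the central vertex, except for the site $0$, and let $r$ be the diagonal entry at this site. We first claim that
\begin{equation}\label{refl}
\E\frac1{1+\cG}\le4\,\E|r|^2+\frac1n .
\end{equation}
Condition on the other vertices, and suppose $\cG\le n$. Close the central vertex in steps down to $k=\max(1,\lceil2\cG\rceil)$ channels. By Lemma \ref{one}(b), its diagonal block has mean square norm at least $k-\cG\ge k/2$. After rotation each entry has mean square at least $1/(2k)$, and further closings increase this. The final entry has the law of $r$, which gives \eqref{refl}.

Choose $j$ so large that the central cell of level $j$ contains the box. Let $\Omega$ be the event that $0$ is safe at all levels $i<j$ and is $j$-good. Theorem \ref{induction} gives $\PP(\Omega^c)\le1/L_0$. On $\Omega$, the site $0$ is the only lead of $O_j$ in the box. Its diagonal entry $r'$ in the system $B(0,4L_j)$ satisfies $|r'|^2\le12\delta_0$.

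Let $r''$ be the diagonal entry in that system when all other sites are closed. By the martingale property, $r$ is the conditional mean of $r''$ given the data at the interior vertices of the box. On $\Omega$, $r'$ is the conditional mean of $r''$ given the configuration of level $j$, and this configuration determines $r$. Hence
\[
\E|r|^2=\E\,\bar rr''\le|\E\,1_\Omega\bar rr'|+\PP(\Omega^c)\le\sqrt{12\delta_0}+L_0^{-1}.
\]
This is at most $\frac14\beta^{-c_1}$ for a small $c_1>0$. Since $1+\cG\sinh^2\theta\ge(1+\cG)\tanh^2\theta$, the claim follows from \eqref{refl} and Lemma \ref{network}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(b)]
The torus of sites has side $M=s\ell$. Choose $j$ with $L_j^2\le M<L_{j+1}^2$. All sites are $j$-good, except with probability $L_{j+1}^{-2d}$. Let $O'$ consist of the leads of $O_j$ in $V_0\cup V_1$, and let $\cG'=\cE'(1_{V_1})$ be the conductance between its two parts.

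Apply Lemma \ref{glue} and Theorem \ref{thin}(a) to $f=1_{V_1}$. The function $\hat f^\sharp$ equals $1$ in $V_1$ and $0$ in $V_0$, away from their boundary cells. So $\|\sD\hat f^\sharp\|_2^2\ge M^{d-2}$. Except with probability $1/(2\ell)$,
\[
\cG'\ge\tfrac12\sigma_jM^{d-2}\ge2y,\qquad y:=c_2\beta\ell^{d-2}.
\]

Let $\cG=\|t\|_2^2$. We pass from $\cG$ to $\cG'$ by reducing the vertices of $V_0\cup V_1$ and then closing their sites in $O_0\setminus O_1$, in $O_1\setminus O_2$, and so on. Each of these sets is determined by data already revealed. By Lemma \ref{one}(b), $\E[\cG'\mid\cG]\le\cG$. Thus $\PP(\cG<y)\le2\PP(\cG'<2y)\le1/\ell$. Lemma \ref{network} gives
\[
1-\cZ_\ell(\theta)\ge\Big(1-\frac1\ell\Big)\frac{y\sinh^2\theta}{1+y\sinh^2\theta},
\]
which implies both claims.
\end{proof}

\begin{proof}[Proof of Theorem \ref{small}]
We use fractional moments in Hilbert--Schmidt norm, as in \cite{AENSS}. For a contraction $A$ and a uniform phase $u$,
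\begin{equation}\label{weak}
\E\|K_1(1-uA)^{-1}K_2\|_2^{1/2}\le C\|K_1\|_2^{1/2}\|K_2\|_2^{1/2}.
\end{equation}
Indeed, normalize both norms to one and put $K=(K_1^*,K_2)$. The holomorphic function $K^*(1-zA)^{-1}K$ is self-adjoint at $0$, and its real part is nonnegative with mean trace $2$ on every circle. So \eqref{weak} follows from Kolmogorov's weak type inequality for conjugate functions with values in a Hilbert space.

Let $\mu(x)=\E\|t\|_2^{1/2}$ when $V_1=\{x\}$ and $V_0$ is the boundary. Lemma \ref{one}(b) gives $\mu(x)\le(2d\beta)^{1/4}\le1$. Suppose that $x$ is not adjacent to the boundary, and first leave the set $Y$ of its neighbors open. Then $S_{xV_0}=0$ and $\|S_{xY}\|_2^2=2d\beta$. Closing $Y$ gives $t=S_{xY}U(1-S_{YY}U)^{-1}S_{YV_0}$. By \eqref{weak} and the submartingale property,
\[
\mu(x)\le C\beta^{1/4}\sum_{y\sim x}\E\|S_{yV_0}\|_2^{1/2}\le C\beta^{1/4}\sum_{y\sim x}\mu(y).
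\]
For small $\beta$, iteration gives $\mu(0)\le2^{1-\ell}$. Finally, $1-\det(1+vtt^*)^{-1}\le\min(1,v\|t\|_2^2)\le v^{1/4}\|t\|_2^{1/2}$ for $v\ge0$.
\end{proof}

\appendix
\section{The network representation}

We prove Lemma \ref{network}. The color--flavor transformation \cite{Zir,Zir2} states that, for $N\ge2$ and arbitrary supervectors $\psi_\pm,\bar\psi_\pm$ in $\C^N\otimes\C^{1|1}$,
\begin{equation}\label{cft}
\int_{U(N)}dU\,e^{\bar\psi_+U\psi_++\bar\psi_-U^*\psi_-}=\int DQ\,\SDet(1-\tilde ZZ)^N\,e^{\bar\psi_+Z\psi_-+\bar\psi_-\tilde Z\psi_+}.
\end{equation}
Let $Z$ act as $Z_x$ on each channel of the vertex $x$, and likewise for $\tilde Z$ and $Q$. For a contraction $S$ on the channels, define
\[
\Phi_S(Q)=\frac{\SDet(1-Z\tilde Z)}{\SDet(1-SZS^*\tilde Z)}.
\]

Suppose first that $\|S\|<1$. Then the inverse of the denominator is the uniformly convergent Gaussian superintegral of
\[
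\exp\big(-\bar\psi_+\psi_+-\bar\psi_-\psi_-+\bar\psi_+ZS^*\psi_-+\bar\psi_-\tilde ZS\psi_+\big).
\]
Apply \eqref{cft} at each vertex outside $V_0\cup V_1$, with $S\psi_+$ and $S^*\psi_-$ in place of $\psi_\pm$. Then integrate out the fields at these vertices. The bosonic and fermionic determinants cancel, and $S,S^*$ are replaced by the closed matrix $S'$ and its adjoint. With $r$ the diagonal block of $S'$ at $V_1$, we get
\begin{equation}\label{exact}
\int\prod_xDQ_x\,\Phi_S=\E\,\Phi_{S'}=\E\det\big(1+\sinh^2\theta\,(1-rr^*)\big)^{-1}.
\end{equation}

Take $S$ to be $\lambda<1$ times the matrix of Sect.~\ref{s32}. As $\lambda\to1$, $1-rr^*$ tends to $tt^*$ almost surely, so the right side converges by bounded convergence. On the left, $\Phi_S=\prod_{x\sim y}\phi_\lambda(Q_x,Q_y)^n$, where $\phi_\lambda$ is the factor of one pair of channels. In terms of the projection $\Pi=(1+Q)/2$,
\begin{equation}\label{global}
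\Phi_S=\SDet\big(1-\Pi+\operatorname{diag}(S^{-1},S^*)\Pi\big)^{-1}.
\end{equation}
This formula is valid on the whole target, and shows that $\phi_1$ is invariant under simultaneous conjugation of its arguments. Evaluating at $Q'=\Lambda$ gives
\[
\phi_1(Q,Q')=\SDet\Big(1-\frac\beta{4n}(Q-Q')^2\Big)^{-1/2}.
\]
Hence $\phi_1^n\to\exp(-\frac\beta4\STr QQ')$.

It remains to justify the limits $\lambda\to1$ and then $n\to\infty$ under the integral, for a fixed graph. Let
\[
X_{xy}=\frac{|z_x-z_y|^2}{(1-|z_x|^2)(1-|z_y|^2)},\qquad\rho=\max_x\frac1{1-|z_x|^2}.
\]
Every vertex is connected to $V_0$, so $\rho\le C\prod_{x\sim y}(1+X_{xy})$, with $C$ depending on the graph. Set the Grassmann variables to zero. At $\lambda=1$, the bosonic determinant of one pair in \eqref{global} has modulus $1+\beta X_{xy}/n$. For $\lambda<1$ its modulus is at least $\lambda^4$ times as large, because $|1-\lambda^2\mu|\ge\lambda^2|1-\mu|$ for $|\mu|\le1$. The fermionic determinant is bounded. So the numerical part of $\phi_\lambda$ is at most $C/(1+\beta X_{xy}/n)$ in modulus, and one can take $C=1$ at $\lambda=1$.

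By \eqref{global}, the coefficients of the nilpotent part are at most $C\rho^C$, in any of finitely many charts covering the spheres. At $\lambda=1$ they are at most $C\rho^C/n$, with $C$ depending on $\beta$. Each edge has only eight Grassmann variables, so at most eight of its $n$ factors contribute a nilpotent part. The other factors decay faster than any prescribed power of $\rho$ once $n$ is large, uniformly in $\lambda$ near $1$ for fixed $n$, and uniformly in $n$ at $\lambda=1$. The density of $DQ$ grows polynomially in $\rho$. Both limits therefore follow by dominated convergence.\qed

\end{document}
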